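\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sK}{\mathsf{K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}

\title[Normal matrices without local parametrix problems]{Random Normal Matrices without Local Parametrix Problems: Fluctuations for Disconnected and Singular Droplets}
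\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We determine the fluctuations of linear statistics in the random normal matrix model for every potential that is real-analytic and strictly subharmonic near its coincidence set. The droplet may have any number of components, holes, cusps and double points, and spectral outposts are allowed. Without outposts, the law is asymptotically that of a Gaussian plus independent discrete Gaussians whose centres move with $n$. Outposts contribute a Fredholm determinant. We also obtain strong asymptotics of the planar orthogonal polynomials. No local problem is solved at the singular points. An a priori $L^2$-estimate of the exact polynomials is used instead.
\end{abstract}

\section{Introduction}

\subsection{Background}
The eigenvalues of an $n\times n$ random normal matrix with potential $Q$ have the law
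\begin{equation}\label{law}
\frac1{Z_n}\prod_{i<j}|z_i-z_j|^2\prod_{j=1}^n e^{-nQ(z_j)}\,dA(z_j),
\end{equation}
where $dA$ is Lebesgue measure on $\C$. For large $n$ they fill a compact set $S$, the droplet. A basic problem is to find the limiting law of
\begin{equation}
X_n(f):=\sum_{j=1}^n f(z_j)-\Ex\sum_{j=1}^n f(z_j).
\end{equation}
Rider and Vir\'ag \cite{RV} solved it for the Ginibre ensemble, and test functions supported inside $S$ were treated in \cite{AHM1}, \cite{Ber}. Ameur, Hedenmalm and Makarov \cite{AHM2} proved that $X_n(f)$ is asymptotically Gaussian if $Q$ is real-analytic, $S$ is connected and $\partial S$ is everywhere smooth. Other temperatures are covered by \cite{BBNY} and \cite{LS}. The latter paper admits several smooth components, for test functions satisfying conditions that keep the limit Gaussian.

For several components one expects an oscillating discrete Gaussian term, as on the real line (\cite{BDE}, \cite{Shch}, \cite{BG}). Ameur, Charlier and Cronvall confirmed this for rotation invariant potentials (\cite{ACC1}, \cite{ACC2}). They also found that a circle outside $S$ on which the effective potential vanishes, a \emph{spectral outpost}, carries a Heine distributed number of eigenvalues. Ameur and Cronvall \cite{AC2} extended both results to a class of non-radial potentials with a ring-shaped gap or an outpost. To our knowledge the problem has remained open for general disconnected droplets. It has also remained open for droplets with cusps or double points, even connected ones.

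The obstacle lies in the orthogonal polynomials of the weight $e^{-nQ}$. They solve a $\bar\partial$-version of the Fokas--Its--Kitaev problem \cite{IT}. Hedenmalm and Wennman (\cite{HW1}, \cite{HW2}) obtained their asymptotics, and those of the kernel off the droplet, along a smooth Jordan curve (see also \cite{AC1}). Edge universality at smooth boundary points of disconnected droplets is proved in \cite{CW}. Singular points call for local parametrices, which are known only in special models. An example is the Painlev\'e II parametrix at a double point in \cite{BBLM}. For scaling limits at general singular points see \cite{AKMW}.

We get around this with an idea of Piorkowski \cite{P}, who studied orthogonal polynomials on $[-1,1]$. He observed that a local parametrix is unnecessary once the exact solution obeys an a priori $L^p$-estimate. The normalization of the polynomials supplies such an estimate, and Cauchy integrals carry it to nearby contours. Here the same mechanism places every limit of weighted polynomials in a Hardy space of $\C\setminus S$. A sum rule then shows that the singular points carry no variance.

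The result, Theorem \ref{main}, holds for all real-analytic potentials with $\Delta Q>0$ near the coincidence set. In the absence of outposts it reads
\begin{equation}
X_n(f)\approx \text{Gaussian}+\sum_U c^U(f)\cdot\big(N^U_n-\Ex N^U_n\big).
\end{equation}
Here $U$ runs through the components of the complement of $S$, and the $N_n^U$ are independent discrete Gaussian vectors with explicit parameters.

\subsection{Outline of this paper}
Section 2 describes the geometry of the droplet and introduces the model problem, which is an orthogonal projection onto a Hardy space.

In Section 3 we prove the a priori estimate and compare the exact projection with the model. This gives the asymptotics of the orthogonal polynomials (Theorem \ref{proj}).

Section 4 contains the sum rule and the application to linear statistics. We comment on the scope of the method in Section 5. The model problem is solved in the appendix.

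\section{Droplets and model problems}

\subsection{The droplet}
We write $\Delta=\partial\bar\partial$. Let $Q:\C\to(-\infty,\infty]$ be continuous and not identically infinite, with $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. Let $\check Q$ be the largest subharmonic minorant of $Q$ with $\check Q\le\log|z|^2+O(1)$ at infinity. The \emph{coincidence set} $S^*:=\{Q=\check Q\}$ is compact. Our only further assumption is
\begin{equation}\label{H}
Q\text{ is real-analytic and }\Delta Q>0\text{ in a neighbourhood of }S^*.
\end{equation}
Then $\check Q\in C^{1,1}(\C)$, $\check Q=\log|z|^2+O(1)$ at infinity, and
\[
d\sigma:=\pi^{-1}\Delta\check Q\,dA=\pi^{-1}1_{S^*}\Delta Q\,dA
\]
is a probability measure (\cite{ST}, \cite{HM}). The droplet $S$ is its support.

Near $z_0\in\partial S^*$ write $Q(z)=\mathcal Q(z,\bar z)$ with $\mathcal Q$ holomorphic. As in \cite{HS}, solve $\partial_1\mathcal Q(z,s(z))=\partial\check Q(z)$ by the implicit function theorem. The function $s$ is continuous, holomorphic off $S^*$, and equal to $\bar z$ on $S^*$. Sakai's regularity theorem \cite{Sak} states that in this situation one of the following holds near $z_0$:
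\begin{enumerate}[(i)]
\item $\C\setminus S^*$ is one side of a regular analytic arc.
\item $\C\setminus S^*$ has two components, bounded by distinct regular analytic arcs that are tangent at $z_0$ (\emph{double point}).
\item $\C\setminus S^*$ is the image of a half-disc under a map $T$, which is holomorphic on the disc and injective on the closed half-disc, and $T-z_0$ has a double zero at the centre (\emph{cusp}).
\item $S^*$ is contained in a regular analytic arc.
\end{enumerate}
In cases (i)--(iii) we have $S^*=S$ near $z_0$, and in case (iv) $z_0\notin S$. Hence $S^*\setminus S$ is compact. Near this set $Q-\check Q$ is real-analytic, so $S^*\setminus S$ consists of finitely many points and finitely many disjoint analytic Jordan curves. These curves are the \emph{outposts}.

By compactness there are finitely many cusps and double points, which we call \emph{singular}. Likewise $\hat\C\setminus S$ has finitely many components $U$, each finitely connected. We fix one and usually omit the label $U$.

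By Koebe's theorem $U=\psi(\Omega)$, where $\psi$ is conformal and $\Omega$ is bounded by an outer circle $C_0$ and inner circles $C_1,\dots,C_g$. By (i)--(iii) and reflection, $\psi$ is meromorphic near $\overline\Omega$. Let $E\subset\partial\Omega$ be the finite set of preimages of singular points. The zeros of $\psi'$ on $\partial\Omega$ are simple and lie in $E$. Let $\Lambda\subset\Omega$ be the preimage of the outposts in $U$, and put
\[
\Gamma:=\partial\Omega\cup\Lambda,\qquad \delta(\zeta):=\prod_{e\in E}|\zeta-e|.
\]
For $\zeta$ near $\Gamma$, let $\zeta^*$ be the nearest point of $\Gamma$ and $d=d(\zeta)$ the signed distance. Near $\partial\Omega$ we take $d>0$ inside $\Omega$.

\begin{lemma}\label{geom}
The function $V:=\check Q\circ\psi$ continues harmonically across $\partial\Omega$. Near $\Gamma$, the function $v:=Q\circ\psi-V$ satisfies
\begin{equation}\label{vexp}
v=d^2\big(2\lambda(\zeta^*)^2+O(d)\big),\qquad \lambda:=|\psi'|\sqrt{\Delta Q\circ\psi}.
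\end{equation}
Moreover, there are $M\in\mathbb N$ and $c>0$ such that the collar
\[
\cL:=\{\zeta\text{ near }\partial\Omega:\ -c\,\delta(\zeta^*)^M<d\le0\}
\]
has the following properties. The map $\psi$ is injective on $\Omega\cup\cL$, and $\psi(\cL)\subset S$. The closure of $\psi(\cL)$ meets the boundaries of the other components only at singular points. Finally,
\begin{equation}\label{vlow}
v\ge c\,\delta^Md^2\quad\text{on }\Omega\cup\cL\text{ near }\partial\Omega.
\end{equation}
\end{lemma}

\begin{proof}
The boundary values $Q\circ\psi$ of $V$ are real-analytic, which gives the continuation. The function $v$ vanishes on $\Gamma$ together with its gradient, and $\Delta v=\lambda^2$. This proves \eqref{vexp}.

Hence $v/d^2$ is real-analytic near $\partial\Omega$, and there it is positive on $\overline\Omega\setminus E$. By \L ojasiewicz's inequality it is bounded below on this set by a constant times a power of $\delta$. Since $v/d^2$ is Lipschitz, the bound persists on $\cL$ for large $M$ and small $c$.

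The remaining claims need proof only near $E$. At a double point, $S$ is the region between two distinct analytic arcs. At a cusp, let $\iota$ be the nontrivial local holomorphic involution with $\psi\circ\iota=\psi$. Then $\psi^{-1}(S)$ is locally the region between the distinct analytic arcs $\partial\Omega$ and $\iota(\partial\Omega)$. In both cases the arcs have finite order of contact, and it suffices to take $M$ larger than this order.
\end{proof}

\subsection{The model problem}
Let $H^2(\Omega)$ be the Hardy space of $\Omega$. For a smooth real function $w$ on $\Gamma$, let $\Pi^w$ be the orthogonal projection of $L^2(\Gamma,|d\zeta|)$ onto $e^{w/2}H^2(\Omega)$. We extend functions on $\partial\Omega$ harmonically to $\Omega$ and set
\[
\cD(f,h):=\frac1{4\pi}\int_\Omega\nabla f\cdot\nabla h\,dA.
\]
Let $\omega_j$ be the harmonic measure of $C_j$, $1\le j\le g$. Define the positive definite matrix $\sA_{ij}:=\cD(\omega_i,\omega_j)$ and
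\begin{equation}\label{cdef}
c(w):=\sA^{-1}\big(\cD(w,\omega_j)\big)_{j=1}^g,\qquad w^\perp:=w-\sum_jc_j(w)\omega_j.
\end{equation}
Then $w^\perp$ is the real part of a single-valued holomorphic function. Let
\[
\theta(c):=\sum_{N\in\Z^g}e^{c\cdot N-\frac12N\cdot\sA^{-1}N}.
\]
Let $\sK_w$ be the integral operator on $L^2(\Lambda,e^w|d\zeta|)$ whose kernel is the reproducing kernel of $H^2(\Omega)$ for the norm of $L^2(\partial\Omega,e^w|d\zeta|)$. Finally put
\begin{equation}\label{Fdef}
\cF(w):=\tfrac12\cD(w^\perp,w^\perp)+\log\theta(c(w))+\log\det(1+\sK_w).
\end{equation}
The second term is absent if $g=0$, and the third if $U$ contains no outpost. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

\begin{proposition}\label{model}
Let $f$ be smooth on $\Gamma$ and $\Pi=\Pi^w$. Then $[f,\Pi]$ is a Hilbert--Schmidt operator, and
\begin{equation}\label{area}
\|\Pi f(1-\Pi)\|_2^2-\|(1-\Pi)f\Pi\|_2^2=\frac1{2\pi i}\oint_{\partial\Omega}\bar f\,df.
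\end{equation}
If $f$ is real, then
\begin{equation}\label{hess}
\frac12\|[f,\Pi]\|_2^2=\frac{d^2}{dt^2}\Big|_{t=0}\cF(w+tf).
\end{equation}
\end{proposition}

The proof is given in Appendix A.

\section{Approximating weighted polynomials}

\subsection{The boundary layer}
Fix a smooth bounded function $u:\C\to\R$ and an integer $k$. For large $n$ let
\[
\cP_{n,k}:=\{p\,e^{-(nQ-u)/2}:\ \deg p<n+k\}\subset L^2(\C),
\]
and let $P_{n,k}$ be the orthogonal projection onto this space.

Let $A_j$ be the component of $\hat\C\setminus U$ that corresponds to $C_j$. Let $s_n\in[0,1)^g$ be the vector of fractional parts of $n\sigma(A_j)$, and put
\begin{equation}\label{wn}
\kappa_n:=\sum_j(\sA^{-1}s_n)_j\,\omega_j,\qquad w_n:=\kappa_n-\tfrac12\log\Delta Q\circ\psi.
\end{equation}
Around $A_j$, the conjugate period of $V/2$ is $2\pi\sigma(A_j)$ modulo $2\pi$, and that of $\kappa_n/2$ is $-2\pi s_{n,j}$. Hence there is a single-valued function $\Phi_n$ near $\overline\Omega$ with
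\[
|\Phi_n|^2=e^{nV+\kappa_n}.
\]
It is holomorphic and zero-free, except for a pole of order $n$ at $\zeta_\infty:=\psi^{-1}(\infty)$ when $U$ is unbounded. As for every conformal map of a plane domain, $\sqrt{\psi'}$ is single-valued in $\Omega$.

To $q=p\,e^{-(nQ-u)/2}\in\cP_{n,k}$ we associate the function
\begin{equation}\label{Gdef}
G:=\frac{(p\circ\psi)\sqrt{\psi'}}{a_n\Phi_n},\qquad a_n:=\Big(\frac{2n}\pi\Big)^{1/4}.
\end{equation}
It continues across $\partial\Omega\setminus E$, has a pole of order at most $k$ at $\zeta_\infty$, and satisfies
\begin{equation}\label{qG}
q\circ\psi=\mathsf e_n\,e^{(u\circ\psi+\kappa_n)/2}\,G,\qquad \mathsf e_n:=\frac{a_n\Phi_n\,e^{-nv/2}}{|\Phi_n|\sqrt{\psi'}}.
\end{equation}
Accordingly we put $H_k^2:=(\zeta-\zeta_\infty)^{-k}H^2(\Omega)$ if $U$ is unbounded, and $H^2_k:=H^2(\Omega)$ otherwise.

The functions $\kappa_n$ range over a bounded finite-dimensional set. Unless stated otherwise, we work along a subsequence on which they converge for every $U$, and we write
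\[
w:=u\circ\psi+\lim w_n.
\]
Let $\mathbf\Gamma$ be the disjoint union of the sets $\Gamma\setminus E$ over all $U$. Let
\[
\cE_k:=\bigoplus_Ue^{w/2}H^2_k\subset L^2(\mathbf\Gamma),
\]
and let $\Pi_k$ be the orthogonal projection onto $\cE_k$. Thus $\Pi_0=\bigoplus_U\Pi^w$.

For $\varphi\in C_c(\mathbf\Gamma)$ and large $n$, define $J_n\varphi\in L^2(\C)$ by
\[
(J_n\varphi)(\psi(\zeta)):=\mathsf e_n(\zeta)\,\varphi(\zeta^*)\,\Delta Q(\psi(\zeta^*))^{1/4}
\quad\text{if }|d|<n^{-2/5},\ \zeta^*\in\operatorname{supp}\varphi,
\]
and by zero elsewhere. Substitute $d=\tau n^{-1/2}$ and use \eqref{vexp} together with
\begin{equation}\label{gauss}
\sqrt{2/\pi}\int_\R e^{-2\lambda^2\tau^2}d\tau=\lambda^{-1}.
\end{equation}
This gives $\|J_n\varphi\|\to\|\varphi\|$.

We use the notions of convergence of \cite{KuSh}. A bounded sequence $q_n\in L^2(\C)$ converges \emph{weakly} to $\eta\in L^2(\mathbf\Gamma)$ if $\langle q_n,J_n\varphi\rangle\to\langle\eta,\varphi\rangle$ for all $\varphi\in C_c(\mathbf\Gamma)$. It converges \emph{strongly} if in addition $\|q_n\|\to\|\eta\|$. In that case $\|q_n-J_n\varphi\|\to\|\eta-\varphi\|$. The following facts are then immediate:
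\begin{enumerate}[(i)]
\item Every bounded sequence has a weakly convergent subsequence.
\item The inner product of a weakly and a strongly convergent sequence tends to the inner product of the limits.
\item If $q_n\to\eta$ strongly and $b$ is bounded and continuous, then $bq_n\to(b\circ\psi)\eta$ strongly.
\end{enumerate}

\subsection{The a priori estimate}
The next lemma replaces the local analysis at the singular points. We write $\partial_r\Omega$ for the union of the circles in $\Omega$ at distance $r$ from $\partial\Omega$.

\begin{lemma}\label{apriori}
Let $q_n\in\cP_{n,k}$ with $\|q_n\|\le1$, and let $G_n$ be the associated functions \eqref{Gdef}. There are constants $C,r_0,R$ such that
\begin{equation}\label{ap}
\int_{\partial_r\Omega}|G_n|^2|\psi'|\,|d\zeta|\le C,\qquad 2n^{-1/2}\le r\le r_0,
\end{equation}
and $\int_{|z|>R}|z\,q_n|^2dA\to0$. If $q_n\to\eta$ weakly, then $G_n$ converges locally uniformly in $\Omega\setminus\{\zeta_\infty\}$ to some $G\in H^2_k$, and $\eta=e^{w/2}G$ on $\Gamma$. In particular $\eta\in\cE_k$.
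\end{lemma}

\begin{proof}
By \eqref{qG} and a change of variables,
\begin{equation}\label{areabound}
\int|G_n|^2|\psi'|\,e^{-nv}\,dA\le Cn^{-1/2}.
\end{equation}
The integral may be taken over $\Omega$, or over a small neighbourhood of a compact arc of $\partial\Omega\setminus E$.

We have $nv\le C$ for $n^{-1/2}<d<2n^{-1/2}$, also near $E$. So \eqref{ap} holds for some $r=r_n$ in this range. Consider
\[
B_n:=(\zeta-\zeta_\infty)^{k+1}G_n\sqrt{\psi'},
\]
where the first factor is omitted if $U$ is bounded. This function is holomorphic in $\Omega$, and we represent it by its Cauchy integral over $\partial_{r_n}\Omega$. The Cauchy integral over one circle is uniformly bounded in $L^2$ on the nearby concentric circles, and uniformly bounded away from that circle. This proves \eqref{ap} and shows that $B_n$ is locally bounded in $\Omega$. In particular
\[
|q_n|^2\le Cn^{1/2}|z|^{2k-2}e^{-n(Q-\check Q)}
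\]
near infinity, which gives the tail estimate.

Now let $q_n\to\eta$ weakly, and pass to a subsequence on which $G_n$ has a locally uniform limit $G$. By \eqref{ap}, the limit of $B_n$ lies in $H^2(\Omega)$. Thus $G$ has boundary values in $L^2_{loc}(\partial\Omega\setminus E)$. We claim that, in the coordinates $(\zeta^*,d)$,
\begin{equation}\label{layer}
G_n(\zeta^*,\tau n^{-1/2})\to G(\zeta^*)\quad\text{weakly in }L^2_{loc}\big((\Gamma\setminus E)\times\R\big).
\end{equation}
On $\Lambda$ this is clear. On $\partial\Omega\setminus E$ the left side is locally bounded in $L^2$ by \eqref{areabound}. For $\varphi\in C_c^\infty(\partial\Omega\setminus E)$ put
\[
m_n(d):=\int G_n(\zeta^*,d)\,\varphi(\zeta^*)\,|d\zeta^*|.
\]
The Cauchy--Riemann equations in polar coordinates and an integration by parts give
\[
|m_n'(d)|\le C\int_{\operatorname{supp}\varphi}|G_n(\zeta^*,d)|\,|d\zeta^*|.
\]
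By \eqref{ap} this is bounded for $2n^{-1/2}\le d\le r_0$. By \eqref{areabound} and H\"older's inequality, its integral over $|d|\le Tn^{-1/2}$ is at most $C_Tn^{-1/2}$. Hence
\[
|m_n(\tau n^{-1/2})-m_n(r)|\le Cr+C_Tn^{-1/2},\qquad |\tau|\le T.
\]
Letting $n\to\infty$ and then $r\to0$ proves \eqref{layer}.

The $L^2$-norm of $J_n\varphi$ on $|d|>Tn^{-1/2}$ tends to zero as $T\to\infty$, uniformly in large $n$. Therefore \eqref{qG}, \eqref{gauss} and \eqref{layer} give $\langle q_n,J_n\varphi\rangle\to\langle e^{w/2}G,\varphi\rangle$ for $\varphi\in C_c(\Gamma\setminus E)$. So $\eta=e^{w/2}G$ on $\Gamma$. This determines $G$, so the whole sequence converges. It also shows that $G\in L^2(\partial\Omega)$.

It remains to exclude singularities at $E$. Let $e_\varepsilon$ be the point at distance $\varepsilon$ from $e\in E$ on the exterior normal, and put
\begin{equation}\label{beps}
b_\varepsilon(\zeta):=\prod_{e\in E}\frac{\zeta-e}{\zeta-e_\varepsilon}.
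\end{equation}
These functions are uniformly bounded on $\overline\Omega$ and tend to $1$ off $E$. Since $b_\varepsilon/\sqrt{\psi'}$ is bounded near $\partial\Omega$, we have $b_\varepsilon G\in H^2_k$. Moreover $b_\varepsilon G\to G$ in $L^2(\partial\Omega)$. Hence $G\in H^2_k$.
\end{proof}

\subsection{Trial polynomials}
We use H\"ormander's estimate with the subharmonic weight $\phi=(n-|k|)\check Q$ (cf.\ \cite{AHM0}). It states that for bounded $\alpha$ supported in $S$, the equation $\bar\partial h=\alpha$ has a solution with
\[
\int_\C|h|^2e^{-\phi}\,dA\le\int_S\frac{|\alpha|^2}{\Delta\phi}\,e^{-\phi}\,dA.
\]
Finiteness of the left side forces $h=O(z^{n-|k|-2})$ at infinity. Also $e^{-nQ}\le Ce^{-\phi}$ on $\C$, and the two weights are comparable on $S$. Consequently, if $\bar\partial y$ is bounded and supported in $S$, and $y=O(z^{n+k-1})$, then
\begin{equation}\label{horm}
\operatorname{dist}\big(ye^{-(nQ-u)/2},\cP_{n,k}\big)^2\le\frac Cn\int_S|\bar\partial y|^2e^{-nQ}\,dA.
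\end{equation}

\begin{lemma}\label{trial}
The strong limits of sequences $q_n\in\cP_{n,k}$ span a dense subspace of $\cE_k$.
\end{lemma}

\begin{proof}
Fix $U$. Let $G\in H^2_k$ be holomorphic across $\partial\Omega$ and vanish to order at least $M+2$ on $E$. Such functions are dense, as one sees on multiplying by $b_\varepsilon^{M+2}$.

Let $\chi_0$ be smooth, equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$. Put $\chi:=1$ on $\Omega$ and $\chi:=\chi_0\big(-d/(c\,\delta(\zeta^*)^M)\big)$ on $\cL$. Then $|\nabla\chi|\le C\delta^{-M}$. Define
\[
y_n\circ\psi:=a_n\chi G\,\Phi_n/\sqrt{\psi'}\quad\text{on }\Omega\cup\cL,
\]
and $y_n:=0$ elsewhere.

This function is smooth off the singular points and bounded near them, and $y_n=O(z^{n+k-1})$. Its $\bar\partial$-derivative is bounded and supported in $S$. As $v\ge0$ on $\cL$,
\[
\int_S|\bar\partial y_n|^2e^{-nQ}dA=a_n^2\int_\cL|\bar\partial\chi|^2|G|^2|\psi'|^{-1}e^{\kappa_n-nv}dA\le Cn^{1/2}.
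\]
By \eqref{horm}, the distance of $\tilde q_n:=y_ne^{-(nQ-u)/2}$ from $\cP_{n,k}$ tends to zero. It therefore suffices to show that $\tilde q_n$ converges strongly to the function that equals $e^{w/2}G$ on $\Gamma$ and vanishes on the rest of $\mathbf\Gamma$.

Weak convergence follows from \eqref{vexp} and \eqref{gauss}. For the norm we have
\[
\|\tilde q_n\|^2=a_n^2\int_{\Omega\cup\cL}|\chi G|^2|\psi'|\,e^{u\circ\psi+\kappa_n-nv}\,dA.
\]
Near $\Gamma$, \eqref{vexp}, \eqref{vlow} and $|G|^2\le C\delta^M$ give $|G|^2e^{-nv}\le C(1+nd^2)^{-1}$. Substitute $d=\tau n^{-1/2}$. By dominated convergence, a neighbourhood of $\Gamma$ contributes $\int_\Gamma|G|^2e^w|d\zeta|+o(1)$.

Near an isolated point of $S^*$ we have $\Delta v>0$. Hence there are Cartesian coordinates $(x_1,x_2)$ with $\partial_2^2v\ge c'>0$ on a small square, and
\[
n^{1/2}\int e^{-nv}dx_2\le C\exp\big(-n\min_{x_2}v\big).
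\]
The right side tends to zero for all but one $x_1$, so the square contributes $o(1)$. The remaining region contributes an exponentially small amount, by the growth assumption on $Q$.
\end{proof}

\subsection{Convergence of the projections}
Let $p_m$ be the orthonormal polynomial of degree $m$ for the weight $e^{-nQ+u}$, and put $q_{n,m}:=p_me^{-(nQ-u)/2}$. The space $\cE_{k+1}\ominus\cE_k$ is one-dimensional and belongs to the unbounded component. Let $\eta_k$ be a unit vector in it.

\begin{theorem}\label{proj}
If $q_n\to\eta$ strongly, then $P_{n,k}q_n\to\Pi_k\eta$ strongly. After multiplication by unimodular constants, $q_{n,n+k}\to\eta_k$ strongly.

Moreover, the following holds along the full sequence for the unbounded component. Let $G_{n,k}$ be a unit vector of $H^2_{k+1}\ominus H^2_k$ for the norm of $L^2(\Gamma,e^{u\circ\psi+w_n}|d\zeta|)$, with suitably chosen phase. Then
\begin{equation}\label{opasy}
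p_{n+k}\circ\psi=\Big(\frac{2n}\pi\Big)^{1/4}\frac{\Phi_n}{\sqrt{\psi'}}\big(G_{n,k}+o(1)\big)
\end{equation}
locally uniformly in $\Omega\setminus\{\zeta_\infty\}$.
\end{theorem}

\begin{proof}
Let $\eta'$ be a weak limit point of $P_{n,k}q_n$. By Lemma \ref{apriori}, $\eta'\in\cE_k$. If $q_n''\in\cP_{n,k}$ converges strongly to $\eta''$, then $\langle P_{n,k}q_n,q_n''\rangle=\langle q_n,q_n''\rangle$ gives $\langle\eta',\eta''\rangle=\langle\eta,\eta''\rangle$. By Lemma \ref{trial}, $\eta'=\Pi_k\eta$. The convergence is strong because
\[
\|P_{n,k}q_n\|^2=\langle P_{n,k}q_n,q_n\rangle\to\|\Pi_k\eta\|^2.
\]

Now choose $\varphi\in C_c(\mathbf\Gamma)$ with $\langle\varphi,\eta_k\rangle\ne0$. Then $(P_{n,k+1}-P_{n,k})J_n\varphi$ is a multiple of $q_{n,n+k}$ and converges strongly to $\langle\varphi,\eta_k\rangle\eta_k$. This is the second claim.

Lemma \ref{apriori} then gives \eqref{opasy} along our subsequence, since $G_{n,k}$ depends continuously on $\kappa_n$. Every subsequence contains one on which the $\kappa_n$ converge, so \eqref{opasy} holds in general.
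\end{proof}

The functions $G_{n,k}$ solve the extremal problem that appears in Widom's work on systems of curves \cite{Wid}.

\section{Application to linear statistics}

\subsection{The bulk}
Let $K_n$ be the kernel of $P_n:=P_{n,0}$. The following fact is standard (\cite{AHM1}, \cite{Ber}). We include a proof for our weights.

\begin{lemma}\label{bulk}
Let $z_0$ be an interior point of $S$ and $\rho:=\Delta Q(z_0)$. Then
\[
n^{-2}|K_n(z_0+\xi n^{-1/2},z_0)|^2\to(\rho/\pi)^2e^{-\rho|\xi|^2}\quad\text{in }L^1(dA(\xi)).
\]
\end{lemma}

\begin{proof}
Write $Q=2\re H+\rho|z-z_0|^2+O(|z-z_0|^3)$, where $H$ is a quadratic polynomial and $H(z_0)$ is real. Let $\chi_n$ be a radial cut-off around $z_0$ at scale $n^{-2/5}$, and put
\[
\tilde q_n:=\sqrt{n\rho/\pi}\,\chi_n\,e^{nH-nQ/2+(u-u(z_0))/2}.
\]
Then $|\tilde q_n|^2=(1+o(1))(n\rho/\pi)\chi_n^2e^{-n\rho|z-z_0|^2}$. By \eqref{horm}, $\|P_n\tilde q_n-\tilde q_n\|\to0$.

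The mean value property of $pe^{-nH}$ gives, uniformly in $q=pe^{-(nQ-u)/2}\in\cP_{n,0}$,
\[
\langle q,\tilde q_n\rangle=(1+o(1))\sqrt{\pi/(n\rho)}\,q(z_0)+o(\|q\|),
\]
where the first $o(1)$ does not depend on $q$. Hence $\sqrt{\pi/(n\rho)}\,K_n(\cdot,z_0)-\tilde q_n\to0$ in $L^2$.
\end{proof}

\subsection{A sum rule for the variance}
Replace $nQ$ by $nQ-u$ in \eqref{law}. The resulting point process is determinantal with kernel $K_n$, so the variance of $\sum f(z_j)$ equals
\[
\Var_n^u(f)=\frac12\iint|f(z)-f(z')|^2|K_n(z,z')|^2\,dA(z)\,dA(z').
\]
For the function $z$, the corresponding integral is known exactly. As $z\cP_{n,-1}\subset\cP_{n,0}$ and $z\cP_{n,0}\subset\cP_{n,1}$, we have
\begin{equation}\label{sum}
\iint|z-z'|^2|K_n|^2=2\|(1-P_n)zP_n\|_2^2=2|\langle zq_{n,n-1},q_{n,n}\rangle|^2=2\frac{h_n}{h_{n-1}}.
\end{equation}
Here $h_m$ is the least squared norm of a monic polynomial of degree $m$. Bounding variances by this ratio is a familiar device on the real line (see \cite{BD}). We shall show that the bulk and the model projection together exhaust \eqref{sum}.

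From now on $f:\C\to\R$ is smooth and bounded, with Lipschitz constant $L<\infty$.

\begin{proposition}\label{var}
Along our subsequence,
\[
\Var_n^u(f)\to\frac1{4\pi}\int_S|\nabla f|^2dA+\frac12\sum_U\|[f\circ\psi,\Pi^w]\|_2^2.
\]
\end{proposition}

\begin{proof}
Put $\Pi:=\Pi_0$, and let $\mathsf S(x,y)$ be its kernel off the diagonal. Consider
\[
b_f(z,z'):=|f(z)-f(z')|^2,\qquad b_0(z,z'):=|z-z'|^2,
\]
and the linear functional, defined on their span,
\begin{align*}
I(b):={}&\int_S\int_\C\lim_{n\to\infty}nb(z,z+\xi n^{-1/2})\,\frac{\Delta Q(z)^2}{\pi^2}e^{-\Delta Q(z)|\xi|^2}dA(\xi)\,dA(z)\\
&+\iint_{\mathbf\Gamma\times\mathbf\Gamma}b(\psi(x),\psi(y))\,|\mathsf S(x,y)|^2|dx||dy|.
\end{align*}
Evaluating the Gaussian integrals gives
\[
I(b_f)=\frac1{2\pi}\int_S|\nabla f|^2dA+\|[f\circ\psi,\Pi]\|_2^2,\qquad I(b_0)=\frac{|S|}\pi+\|[\psi,\Pi]\|_2^2,
\]
where $|S|$ is the area of $S$.

\emph{Step 1.} We show that every $b\ge0$ in the span satisfies
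\begin{equation}\label{fatou}
\liminf_{n\to\infty}\iint b\,|K_n|^2\ge I(b).
\end{equation}
By Lemma \ref{bulk} and Fatou's lemma, the region $|z-z'|<\varepsilon$ contributes at least the first term of $I(b)$.

Next let $\gamma,\gamma'\subset\mathbf\Gamma$ be compact arcs whose images have disjoint neighbourhoods $O,O'$. Take finite orthonormal systems $\varphi_i,\varphi_j'\in C_c(\mathbf\Gamma)$ supported in $\gamma$ and $\gamma'$. Their images under $J_n$ are asymptotically orthonormal, and are supported in $O$ and $O'$ for large $n$. Bessel's inequality and Theorem \ref{proj} give
\[
\liminf_{n\to\infty}\iint_{O\times O'}|K_n|^2\ge\sum_{i,j}|\langle\Pi\varphi_j',\varphi_i\rangle|^2.
\]
The supremum of the right side over all such systems is $\iint_{\gamma\times\gamma'}|\mathsf S|^2$. Now use many short disjoint arcs and the continuity of $b$. It follows that the region $|z-z'|>\varepsilon$ contributes at least the part of the second term with $|\psi(x)-\psi(y)|>2\varepsilon$. Letting $\varepsilon\to0$ proves \eqref{fatou}.

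\emph{Step 2.} We show that $\iint b_0|K_n|^2\to I(b_0)$. By Theorem \ref{proj} and the tail estimate of Lemma \ref{apriori}, the quantity \eqref{sum} tends to $2\beta$, where $\beta:=|\langle\psi\eta_{-1},\eta_0\rangle|^2$. Since $\psi\cE_k\subset\cE_{k+1}$, we have
\[
\beta=\|(1-\Pi)\psi\Pi\|_2^2.
\]
The integral $\frac1{2\pi i}\oint_{\partial\Omega}\bar\psi\,d\psi$ equals $|U|/\pi$ for bounded $U$, and $-|\C\setminus U|/\pi$ for the unbounded component. The sum over all $U$ is $-|S|/\pi$. Hence \eqref{area} gives $\|[\psi,\Pi]\|_2^2=2\beta-|S|/\pi$, that is, $I(b_0)=2\beta$.

\emph{Step 3.} Apply \eqref{fatou} to $b_f$ and to $L^2b_0-b_f$, which are both nonnegative. Together with Step 2 this yields $\iint b_f|K_n|^2\to I(b_f)$.
\end{proof}

\subsection{The large $n$ limit}
We now return to the full sequence and to the law \eqref{law}.

\begin{theorem}\label{main}
Let $Q$ satisfy \eqref{H}, and let $f:\C\to\R$ be smooth and bounded with bounded gradient. For each component $U$ of $\hat\C\setminus S$ put
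\[
F_n^U(t):=\cF(w_n+t\,f\circ\psi),
\]
with $\cF$ given by \eqref{Fdef} and $w_n$ by \eqref{wn}. Then, as $n\to\infty$,
\begin{equation}\label{mainformula}
\log\Ex\,e^{X_n(f)}=\frac1{8\pi}\int_S|\nabla f|^2dA+\sum_U\Big(F^U_n(1)-F^U_n(0)-(F^U_n)'(0)\Big)+o(1).
\end{equation}
\end{theorem}

\begin{proof}
The terms $F_n^U$ and their derivatives depend continuously on $\kappa_n$. So it suffices to argue along a subsequence on which all $\kappa_n$ converge. Taylor's formula for the cumulant generating function reads
\[
\log\Ex\,e^{X_n(f)}=\int_0^1(1-t)\Var_n^{tf}(f)\,dt.
\]
By Proposition \ref{var} with $u=tf$ and by \eqref{hess}, for each $t$,
\[
\Var_n^{tf}(f)=\frac1{4\pi}\int_S|\nabla f|^2dA+\sum_U(F_n^U)''(t)+o(1).
\]
By \eqref{sum}, $\Var_n^{tf}(f)\le L^2h_n/h_{n-1}$. Passing from $u=0$ to $u=tf$ changes this ratio by a factor of at most $e^{2\|f\|_\infty}$, and for $u=0$ the ratio converges. Dominated convergence finishes the proof.
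\end{proof}

Formula \eqref{mainformula} applies to all real multiples of $f$ and to linear combinations of test functions. It therefore determines the joint asymptotic law of any finite family of linear statistics. Without outposts this law is explicit.

\begin{corollary}\label{cor}
Suppose in addition that there are no outposts. For each $U$ let $N_n^U$ be a random vector in $\Z^g$ with
\begin{gather*}
\mathbb P(N_n^U=N)\propto\exp\Big(-\tfrac12(N-x_n)\cdot\sA^{-1}(N-x_n)\Big),\\
x_{n,j}:=n\sigma(A_j)-\tfrac12\cD(\log\Delta Q\circ\psi,\omega_j).
\end{gather*}
Let $Y$ be a centred Gaussian variable with variance
\[
\frac1{4\pi}\int_S|\nabla f|^2dA+\sum_U\cD\big((f\circ\psi)^\perp,(f\circ\psi)^\perp\big),
\]
and let $Y$ and the $N_n^U$ be independent. Then the L\'evy distance between the laws of $X_n(f)$ and of
\begin{equation}\label{limitlaw}
Y+\sum_Uc(f\circ\psi)\cdot\big(N_n^U-\Ex N_n^U\big)
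\end{equation}
tends to zero.

In particular, let $S$ be connected, with or without cusps and double points. Then $X_n(f)$ converges in law to a centred Gaussian with variance $\frac1{4\pi}\int_\C|\nabla f^S|^2dA$. Here $f^S$ is the bounded harmonic extension of $f|_S$ to $\C$.
\end{corollary}

\begin{proof}
By \eqref{cdef} and \eqref{wn}, $\sA\,c(w_n)\equiv x_n$ modulo $\Z^g$. Up to an integer shift of $N_n^U$, which the centring removes, $\theta(c(w_n)+c)/\theta(c(w_n))$ is thus the Laplace transform of $N_n^U$. Hence the right side of \eqref{mainformula} for $tf$ is, up to $o(1)$, the cumulant generating function of \eqref{limitlaw} at $t$.

Along any subsequence on which the $\kappa_n$ converge, both Laplace transforms converge for all real $t$ to the same limit. So both laws converge to the same law. If $S$ is connected, then $g=0$ for every $U$, and Dirichlet integrals are conformally invariant.
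\end{proof}

\section{Discussion}
The singular points enter our proof only through the estimate \eqref{ap} and through the vanishing of the trial functions on $E$. The sum rule \eqref{sum} excludes any hidden contribution from them. It also makes upper bounds on the off-diagonal kernel unnecessary.

Corollary \ref{cor} has a direct meaning for the numbers of eigenvalues near the components of $S$. Take $f$ equal to $1$ near $A_j$ and to $0$ near the rest of $S$. Then $Y=0$, and the centred count near $A_j$ is asymptotically the $j$-th entry of $N_n^U-\Ex N_n^U$. Counts across different gaps $U$ are asymptotically independent.

The known special cases are recovered as follows. For a connected droplet with smooth boundary we obtain the variance of \cite{AHM2}. For an annular gap $r_1<|z|<r_2$ we have $\sA^{-1}=2\log(r_2/r_1)$, which gives the discrete normal law of \cite{ACC1}. If $Q$ is radial, $S=\{|z|\le r_1\}$ and $|z|=r_2$ is the only outpost, then $\sK_{w_n}$ has the eigenvalues
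\[
\sqrt{\Delta Q(r_1)/\Delta Q(r_2)}\,(r_1/r_2)^{2j+1},\qquad j\ge0.
\]
This gives the Heine law of \cite{ACC2}.

The method has limits. It gives no rate of convergence and says nothing about scaling limits at the singular points. We have centred by the exact expectation, and we do not compute the constant-order term of that expectation, which \cite{AHM2} does in the smooth connected case. The argument is also tied to the determinantal temperature.

\appendix
\section{Solution of the model problem}
We prove Proposition \ref{model}. Formula \eqref{area} is a case of the Helton--Howe trace formula. Without outposts, \eqref{hess} is a form of Fay's identity for the Szeg\H{o} kernel \cite{Fay}. We give a direct argument, which also fixes all normalizations.

\subsection*{Comparison with circles}
Let $\sC$ map $\varphi\in L^2(\Gamma)$ to the values on $\Gamma$ of the Cauchy integral of $\varphi|_{\partial\Omega}$. Let $R_j$ be the corresponding operator for the single circle $C_j$, oriented as part of $\partial\Omega$. It is an orthogonal projection onto a half-line of Fourier modes. Put $\Pi_*:=\bigoplus_{j=0}^gR_j$, extended by zero on $L^2(\Lambda)$.

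The operator $\sC_w:=e^{w/2}\sC e^{-w/2}$ is an idempotent with range $e^{w/2}H^2(\Omega)$, and $\sC_w-\Pi_*$ has a smooth kernel. The Kerzman--Stein identity \cite{KS} reads
\[
\Pi^w(1+\sC_w-\sC_w^*)=\sC_w.
\]
It shows that $\Pi^w-\Pi_*$ is of trace class and depends smoothly on $w$ in trace norm. In particular $[f,\Pi^w]$ is of trace class for smooth $f$.

Write $\Pi=\Pi^w$, $\Pi^\perp=1-\Pi$ and $T(f,h):=\tr(\Pi f\Pi^\perp h\Pi)$. The trace of a commutator does not change under trace class perturbations of its entries. Hence
\begin{equation}\label{HH}
T(f,h)-T(h,f)=\tr[\Pi h\Pi,\Pi f\Pi]=\tr[\Pi_*h\Pi_*,\Pi_*f\Pi_*]=\frac1{2\pi i}\oint_{\partial\Omega}h\,df,
\end{equation}
where the last step is a computation with Fourier series. For $h=\bar f$ this is \eqref{area}.

Put $\Cov^w(f,h):=\frac12(T(f,h)+T(h,f))$. This form is real on real functions, and for real $f$ the left side of \eqref{hess} equals $\Cov^w(f,f)$.

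\subsection*{The Gaussian part}
Assume first that $\Lambda=\emptyset$. If $F$ is holomorphic in $\Omega$ and smooth on $\overline\Omega$, then $\Pi^\perp F\Pi=0$. So \eqref{HH} and Green's formula give, for real $h$,
\[
\Cov^w(\re F,h)=\frac1{4\pi}\oint_{\partial\Omega}h\,d\operatorname{Im}F=\cD(\re F,h).
\]
Moreover $\Pi^{w+\re F}$ is the conjugate of $\Pi^w$ by a unimodular function, so $\Cov^w$ depends only on $c(w)$. Let $1_j$ be the indicator function of $C_j$, and put $w_c:=\sum_{j\ge1}c_j1_j$. Since $\cD(f^\perp,\omega_j)=0$, it remains to prove
\begin{equation}\label{goal}
\Cov^{w_c}(1_i,1_j)=\partial_i\partial_j\log\theta(c).
\end{equation}

\subsection*{The theta function}
Put $m_j(c):=\tr 1_j(\Pi^{w_c}-\Pi_*)$. From
\[
\frac d{dt}\Pi^{w+th}=\frac12(\Pi^\perp h\Pi+\Pi h\Pi^\perp)
\]
we see that $\partial_im_j$ is the left side of \eqref{goal}. Let $\Pi^0$ be the projection for $w=0$, and define for $c\in\C^g$
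\[
X_c:=1-\Pi^0+e^{w_c}\Pi^0,\qquad Y_c:=1-\Pi_*+e^{w_c}\Pi_*,\qquad \Theta(c):=\det(X_cY_c^{-1}).
\]
As $e^{w_c}$ commutes with $\Pi_*$, the function $\Theta$ is entire and $2\pi i$-periodic in each variable, with $\Theta(0)=1$. For real $c$ the operator $X_c$ is invertible, and
\[
(\partial_jX_c)X_c^{-1}=1_je^{w_c/2}\Pi^{w_c}e^{-w_c/2},\qquad(\partial_jY_c)Y_c^{-1}=1_j\Pi_*.
\]
Therefore $\nabla\log\Theta=m$, and $\Theta>0$ on $\R^g$.

Let $\ell\in\Z^g$. Then $\sum_j(\sA^{-1}\ell)_j\omega_j=\log|F|^2$, where $F$ is single-valued, holomorphic and zero-free on $\overline\Omega$, and winds $\ell_j$ times along $C_j$. Replacing $c$ by $c+\sA^{-1}\ell$ conjugates $\Pi^{w_c}$ by $\nu:=|F|/F$. It follows that
\[
m_j(c+\sA^{-1}\ell)-m_j(c)=\tr(\nu R_j\nu^{-1}-R_j)=\ell_j.
\]
Thus $\Theta(c+\sA^{-1}\ell)=\gamma_\ell\,e^{\ell\cdot c}\,\Theta(c)$ with constants $\gamma_\ell>0$. Expand
\[
\Theta(c)=\sum_{N\in\Z^g}\mu_N\,e^{c\cdot N-\frac12N\cdot\sA^{-1}N}.
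\]
The functional equation says that $\mu_N=\gamma_\ell'\mu_{N-\ell}$, with $\gamma'_\ell>0$ independent of $N$. Hence $\Theta(c)=\theta(c+b)/\theta(b)$ for some $b\in\R^g$.

To find $b$, let $\mathsf t$ be the unit tangent of $\partial\Omega$. The antiunitary map $\varphi\mapsto\overline{\mathsf t\varphi}$ sends $H^2(\Omega)$ onto its orthogonal complement \cite{Bell}. It does the same for the range of $\Pi_*$, and it commutes with each $1_j$. So it changes the sign of $\Pi^0-\Pi_*$, which gives $m(0)=0$. Since $\log\theta$ is even and strictly convex, $b=0$. This proves \eqref{goal}, and hence \eqref{hess} for $\Lambda=\emptyset$.

\subsection*{Outposts}
Let $W_1(t)$ and $W_0(t)$ be the positive operators on $H^2(\Omega)$ defined by the quadratic forms
\[
\int_\Gamma|F|^2e^{w+tf}|d\zeta|\qquad\text{and}\qquad\int_{\partial\Omega}|F|^2e^{w+tf}|d\zeta|.
\]
Their difference is of trace class, and $\det(W_0^{-1}W_1)=\det(1+\sK_{w+tf})$. Consequently
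\[
\frac{d^2}{dt^2}\log\det(1+\sK_{w+tf})=\tr(D_1-D_0),\qquad D_i:=W_i^{-1}W_i''-(W_i^{-1}W_i')^2.
\]
The operator $D_i$ is similar to $\Pi f^2\Pi-(\Pi f\Pi)^2=\Pi f\Pi^\perp f\Pi$ on the range of $\Pi$. Here $\Pi$ is the model projection on $\Gamma$ for $i=1$, and on $\partial\Omega$ for $i=0$. So each $D_i$ is of trace class, with trace $\frac12\|[f,\Pi]\|_2^2$. Combining this with the case $\Lambda=\emptyset$ proves \eqref{hess} in general. \qed

\end{document}
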